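\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ep}{\varepsilon}
\newcommand{\crit}{{\mathrm{cr}}}
\newcommand{\Su}{\mathcal S}
\newcommand{\Be}{\mathcal B}

\title{Overturning and extreme solitary water waves with constant vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the limiting behavior of global curves of solitary gravity waves with constant vorticity. For every value of the vorticity, either the curve accumulates at a wave of greatest height with a $120^\circ$ corner, or the Froude number tends to infinity. This removes the degeneration of the conformal map from the alternatives of Haziot and Wheeler. The first case occurs for favorable and for weak adverse vorticity, and the second for strong adverse vorticity. On a fixed shear flow with strong adverse vorticity, the amplitude tends to infinity and all waves far enough along the curve overhang. The proofs combine momentum identities with maximum principles in the physical domain.
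\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Without vorticity, the solitary waves that bifurcate from a uniform stream lead to a wave of greatest height, whose crest is a stagnation point and a corner of $120^\circ$ \cite{AT,AFT}. Computations with constant vorticity \cite{TP,VB} show a second kind of behavior: if the vorticity is adverse and strong enough, the waves grow without bound and their profiles overturn. Haziot and Wheeler \cite{HW} constructed global curves of solitary waves in a formulation that permits both. Their theorem lists three limiting scenarios without deciding between them. To our knowledge, no curve issuing from a shear flow has been shown to contain an overhanging solitary wave.

In this paper we eliminate one of the three scenarios, show that each of the other two occurs, and prove that the waves overturn on every shear flow with sufficiently strong adverse vorticity.

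\subsection{Presentation of the problem}
Let $g$ be the acceleration of gravity, $d$ the asymptotic depth, $\omega$ the vorticity and $F$ the Froude number. In the frame of the wave, the horizontal velocity far from the crest is $F\sqrt{gd}+\omega(Y-d)$. We measure lengths in units of $d$ and velocities in units of $F\sqrt{gd}$, and set
\[
\alpha=\frac1{F^2},\qquad \varpi=\omega\sqrt{d/g},\qquad \gamma=\frac{\varpi}{F}.
\]
The fluid domain $\Omega$ lies between the bed $\Be=\{Y=0\}$ and a free surface $\Su$, which need not be a graph. Writing the velocity as $(U,V)=(-u_Y,u_X)$, the steady Euler equations become
\begin{subequations}\label{problem}
\begin{alignat}{2}
\Delta u&=-\gamma&\qquad&\text{in }\Omega,\\
u=0,\quad |\nabla u|&=q:=\sqrt{1-2\alpha(Y-1)}&&\text{on }\Su,\\
u&=m:=1-\tfrac12\gamma&&\text{on }\Be.
\end{alignat}
For a solitary wave, $\Su$ is asymptotic to the line $Y=1$ and
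\begin{equation}
(U,V)\to(1+\gamma(Y-1),0)\qquad\text{as }|X|\to\infty.
\end{equation}
\end{subequations}
The vorticity is \emph{adverse} if $\gamma>0$ and \emph{favorable} if $\gamma<0$. All our waves are symmetric, and the height of the surface decreases strictly on either side of the crest $(0,H)$. We write $q_c=q(H)$ for the speed at the crest. We write $\theta$ for the angle of the velocity with the horizontal, which lies in $(-\pi,0)$ for $X>0$. The wave \emph{overhangs} if $\min_\Su\theta<-\pi/2$.

There are two natural ways to make $F$ the only parameter. One can fix $\gamma<1$, as in \cite{HW}. Or one can fix $\varpi\in\mathbb R$, which amounts to fixing $g$, $d$ and $\omega$ and varying the wave speed. We treat both.

\subsection{Statement of the main results}
For fixed $\gamma<0$, Theorem~1.1 of \cite{HW} gives a curve of solutions along which
\begin{equation}\label{old}
\min\Big\{q_c^2,\ \inf_\Gamma|\nabla\eta|^2,\ \frac1F\Big\}\longrightarrow0.
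\end{equation}
Here $\xi+i\eta$ is the conformal map from a strip onto $\Omega$, and $\Gamma$ is the top of the strip. For $0<\gamma<1$ the same holds with $(\sup_\Gamma|\nabla\eta|)^{-1}$ in place of $q_c^2$ \cite[Proposition~7.9]{HW}. Our first theorem concerns these same curves and their analogues with $\varpi$ fixed. The terms \emph{monotone wave} and \emph{wave of greatest height} are defined precisely in Sections~\ref{sec:form} and~\ref{sec:extreme}.

\begin{theorem}\label{thm:main}
Fix either $\gamma<1$ or $\varpi\in\mathbb R$. There is a continuous curve $\mathscr C$ of monotone waves, parameterized by $s\in(0,\infty)$ and bifurcating from a shear flow at $s=0$, such that
\begin{equation}\label{new}
\min\Big\{q_c(s),\ \frac1{F(s)}\Big\}\longrightarrow0\qquad\text{as }s\to\infty.
\end{equation}
Exactly one of the following holds.
\begin{enumerate}[label=\rm(\roman*)]
\item There are sequences $s_n\to\infty$ with $F(s_n)$ bounded. Each has a subsequence along which the waves converge to a solitary wave of greatest height with a $120^\circ$ corner at its crest.
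\item $F(s)\to\infty$ as $s\to\infty$.
\end{enumerate}
\end{theorem}

Both alternatives occur.

\begin{theorem}\label{thm:which}
There are absolute constants $0<\gamma_0<\gamma_1<1$, $0<\varpi_0<\varpi_1$ and $K$ with the following properties.
\begin{enumerate}[label=\rm(\alph*)]
\item If $\gamma\le\gamma_0$ or $\varpi\le\varpi_0$ is fixed, then $F$ is bounded along $\mathscr C$. Thus $q_c\to0$ and \textup{(i)} holds.
\item If $\gamma\in[\gamma_1,1)$ or $\varpi\ge\varpi_1$ is fixed, then \textup{(ii)} holds. Moreover $H\le K/\gamma$ along $\mathscr C$, and $q_c\to1$.
\end{enumerate}
\end{theorem}

On a fixed shear flow, the second alternative forces the waves to overturn.

\begin{theorem}\label{thm:over}
Fix $\varpi$ and suppose that \textup{(ii)} holds, as it does for every $\varpi\ge\varpi_1$. Then
\[
H(s)\to\infty\qquad\text{and}\qquad\min_\Su\theta(s)\to-\pi\qquad\text{as }s\to\infty.
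\]
In particular, all waves far enough along $\mathscr C$ overhang. If $\varpi\ge\varpi_1$, then $F/(5\varpi)\le H\le KF/\varpi$ for large $s$.
\end{theorem}

Thus on every linear shear flow the curve either reaches a Stokes corner or overturns.

\begin{remark}
We do not determine which alternative holds for $\gamma_0<\gamma<\gamma_1$ or $\varpi_0<\varpi<\varpi_1$, and our constants are far from optimal. We do not prove that a curve with $\gamma$ fixed overturns, nor do we identify the limiting shape in Theorem~\ref{thm:over}.
\end{remark}

\begin{remark}
Our sign convention is that of the equations in \cite{HW}. In it, overturning is associated with $\gamma>0$, as in \cite{DPMW}. The informal discussion after Theorem~1.1 in the arXiv version of \cite{HW} interchanges the two signs.
\end{remark}

\subsection{Historical considerations}
Wheeler \cite{W13} constructed large unidirectional solitary waves with vorticity. In \cite{W15} he bounded their Froude number under conditions that include constant favorable and weak adverse vorticity. Kozlov and Lokharu \cite{KL} obtained highest waves as limits of unidirectional waves, with a crest angle of $120^\circ$ or $180^\circ$. For $\gamma\le0$, the approach to stagnation in Theorem~\ref{thm:which}(a) is therefore known in substance, and what we add is that the limit has a corner. The possible shapes of a stagnation point with vorticity were classified in \cite{V09,VW}; see \cite{DY,DPY} for recent work on the degenerate ones. For strong adverse vorticity, Lokharu and Wheeler \cite{LW} showed that the first stagnation point appears on the bed. Theorem~\ref{thm:which}(b) follows the curve beyond that point to its end.

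Global curves of periodic waves that may overhang were constructed by Constantin, Strauss and V\u arv\u aruc\u a \cite{CSV}. Hur and Wheeler \cite{HuW} obtained overhanging periodic waves by perturbing explicit solutions without gravity. Cadiot and Haziot \cite{CH} recently gave a computer-assisted proof that the periodic curve overturns for one choice of the parameters. Overturning of internal fronts is proved in \cite{CWW25}, and the construction of \cite{HW} is extended to general vorticity in \cite{CWZ}.

The first overhanging solitary waves are due to D\'avila, del Pino, Musso and Wheeler \cite{DPMW}. They consist of a near-disk joined to a strip by a thin neck, are found by gluing, and are not shown to be connected to a shear flow. Our waves are of a different kind: we prove that such necks never form along $\mathscr C$ when $\varpi\ge\varpi_1$.

\subsection{Outline of the paper}
The guiding observation is that the momentum flux through a horizontal section must carry the weight of the fluid above it. This is consistent with the neck width in \cite{DPMW} being proportional to gravity. When $F$ is bounded, the balance prevents thin necks and leads to uniform regularity. When gravity is weak compared with vorticity, it shows that a neck is either very thin or not thin at all, so that none can appear along a continuous curve. Waves without necks then obey a height bound that keeps the crest away from stagnation.

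Section~\ref{sec:form} fixes the setting and Section~\ref{sec:force} derives the momentum identities. In Section~\ref{sec:froude} we show that every wave with $\gamma\ge0$ and $\alpha+\gamma$ small overhangs, and we bound the Froude number. Section~\ref{sec:strong} contains the height bound, Section~\ref{sec:reg} the uniform regularity, and Section~\ref{sec:extreme} the passage to a wave of greatest height. The theorems are proved in Section~\ref{sec:exist}.

\subsection{Notation}
We write $z=(X,Y)$, and $B_r(z)$ for an open disk. The sets $\Omega^+$ and $\Su^+$ are the parts of $\Omega$ and $\Su$ in $X>0$, and the \emph{axis} is $\{0\}\times[0,H]$. We regard $q=q(Y)$ as a function on all of $\overline\Omega$. Positive constants $c,C$ may change from line to line. Results of \cite{HW} are numbered as in the arXiv version.

\section{Formulation}\label{sec:form}
\subsection{Conformal variables}
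Let $\mathcal R=\mathbb R\times(0,1)$ have top $\Gamma$, and let $\xi+i\eta$ map $\mathcal R$ conformally onto $\Omega$. Following \cite{HW}, put $\zeta=m-u-\frac12\gamma\eta^2$ and $w=(w_1,w_2)=(\eta-y,\zeta-(1-\gamma)y)$. Fix $\beta\in(0,1)$. Let $\mathcal X$ be the space of pairs of harmonic functions in $C^{3+\beta}_{\mathrm b}(\overline{\mathcal R})$ that are even in $x$, vanish on $y=0$, and tend to zero at infinity together with their first and second derivatives. Then \eqref{problem} becomes $\mathscr F(w;\gamma,\alpha)=0$ on $\Gamma$, where
\begin{align*}
\mathscr F_1&=w_2+\gamma w_1+\tfrac12\gamma w_1^2,\\
\mathscr F_2&=\big(1+w_{2y}+\gamma(w_1+w_{1y}+w_1w_{1y})\big)^2-(1-2\alpha w_1)\big(w_{1x}^2+(1+w_{1y})^2\big).
\end{align*}
Set $\lambda=\inf_{\mathcal R}4(1-2\alpha w_1)^2|\nabla\eta|^2$. A \emph{monotone wave} is a solution $w\in\mathcal X$ with $\alpha>0$, $\alpha+\gamma<1$ and $\lambda>0$, such that $V<0$ for $x>0$, $0<y\le1$.

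On that set $\eta_x<0$ by \cite[Lemma~4.1]{HW}, and so $\xi_y>0$. Since $\xi_x=\eta_y>0$ on the bed, $\xi>0$ for $x>0$. Hence $\xi+i\eta$ is injective on $\partial\mathcal R$, and therefore on $\mathcal R$. It follows that
\begin{equation}\label{shape}
\Omega=\{0<Y<H,\ |X|<f(Y)\},
\end{equation}
where $f=\infty$ on $(0,1]$ and $f$ is positive and $C^1$ on $(1,H)$, with $f(1+)=\infty$, $f(H)=0$ and $f'=\cot\theta$. From now on ``wave'' means monotone wave.

\subsection{The velocity field}
The functions $U$ and $V$ are bounded and harmonic, with $U_X+V_Y=0$ and $U_Y-V_X=\gamma$. Where $\nabla u\ne0$, put $t=(\cos\theta,\sin\theta)$ and $\nu=(-\sin\theta,\cos\theta)$. On $\Su$ these are the unit tangent and the outward normal. The two equations become
\begin{equation}\label{frame}
\partial_t|\nabla u|=-|\nabla u|\,\partial_\nu\theta,\qquad \partial_\nu|\nabla u|=\gamma+|\nabla u|\,\partial_t\theta.
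\end{equation}
Since $|\nabla u|^2\nabla\theta=U\nabla V-V\nabla U$, and $q\,\partial_tq=-\alpha\sin\theta$ on $\Su$, we obtain
\begin{equation}\label{theta}
\operatorname{div}(|\nabla u|^2\nabla\theta)=0\ \text{ in }\Omega^+,\qquad q^2\partial_\nu\theta=\alpha\sin\theta\ \text{ on }\Su.
\end{equation}
If $u$ is extended by zero to the half-plane $Y>0$, then as distributions there
\begin{equation}\label{measure}
\Delta u+\gamma\mathbf 1_\Omega=q\,ds|_\Su .
\end{equation}

\begin{lemma}\label{lem:basic}
Every wave satisfies $u>0$ in $\Omega$, $|V|\le1$, $u(X,Y)\le u(0,Y)\le f(Y)$, $U_Y\le\gamma$ on the axis, and
\[
|\nabla u|\le\max\{\sqrt5,1-\gamma\}.
\]
If $\gamma>0$, then $u\le6/\gamma$, and every closed subinterval of $(1,H)$ of length $5/\gamma$ contains a point where $f\le2/\gamma$.
\end{lemma}
\begin{proof}
As $|X|$ increases, $u$ decreases strictly, either to $0$ or to its nonnegative limit at infinity. So $0<u\le u(0,Y)$. The maximum principle gives $|V|\le1$, and integrating $u_X=V$ gives $u(0,Y)\le f(Y)$. Since $V<0$ in $\Omega^+$, we have $V_X\le0$ on the axis and $U_X=-V_Y\ge0$ on the right half of the bed. Thus $U_Y\le\gamma$ on the axis, and $U(0,0)\le U\le1-\gamma$ on $\Be$. As $|\nabla u|^2$ is subharmonic, the gradient bound reduces to $U(0,0)\ge-\sqrt5$. For $\gamma\le0$ we have $U(0,0)\ge q_c>0$.

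Let $\gamma>0$. If $\Omega$ contains a disk of radius $r$, move it upward until it touches $\Su$, and call its center $z_0$. Then $u\ge\gamma(r^2-|z-z_0|^2)/4$ in the disk, so $1\ge q\ge\gamma r/2$ at the point of contact. Hence $r\le2/\gamma$, which proves the claim about $f$.

Now suppose $M=-U(0,0)>\sqrt5$. Then $u(0,Y)\ge m+MY-\gamma Y^2/2$ on the axis. So $H>2M/\gamma$, and $\Omega$ contains the set
\[
|X|+\tfrac12\gamma(Y-M/\gamma)^2<M^2/(2\gamma).
\]
On the disk of radius $2/\gamma$ about $(0,M/\gamma)$, the left side is at most $5/(2\gamma)$. Thus $\Omega$ contains a larger disk, which is a contradiction. Finally, every point of $\Omega$ is within $2/\gamma$ of $\partial\Omega$, so $u\le1+2\sqrt5/\gamma\le6/\gamma$.
\end{proof}

\section{Flow force}\label{sec:force}
The pressure and the momentum flux tensor are
\[
P=\tfrac12(q^2-|\nabla u|^2)-\gamma u,\qquad T=PI+(U,V)\otimes(U,V).
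\]
They satisfy $\operatorname{div}T=(0,-\alpha)$ in $\Omega$ and $T\nu=0$ on $\Su$. We also use $p=2P+\gamma u$, which vanishes on $\Su$ and is superharmonic:
\begin{equation}\label{p}
-\Delta p=2|D^2u|^2-\gamma^2=4(u_{YY}+\tfrac12\gamma)^2+4u_{XY}^2 .
\end{equation}
Functions of this type go back to Weinberger \cite{Wei}, and were applied to waves with adverse vorticity in \cite{KL,LW}.

\subsection{Conjugate flows}
The form $(P+U^2)\,dY-UV\,dX$ is closed and vanishes along $\Su$ and $\Be$. Its integral over a curve from $\Be$ to $\Su$, the \emph{flow force}, is thus independent of the curve.

For $\ell>0$ let $u_\ell(Y)$ solve $u_\ell''=-\gamma$, $u_\ell(0)=m$, $u_\ell(\ell)=0$. Then $-u_\ell'(\ell)=m/\ell+\gamma\ell/2$. Put
\[
\hat Q(\ell)=\Big(\frac m\ell+\frac{\gamma\ell}2\Big)^2+2\alpha(\ell-1),\qquad
\hat S(\ell)=\int_0^\ell\Big(\frac{q^2+(u_\ell')^2}2-\gamma u_\ell\Big)dY.
\]
Every wave has flow force $\hat S(1)$. The function $\hat Q$ is strictly convex, $\hat Q(1)=1$, and $\hat S'=(1-\hat Q)/2$. Consequently, as in \cite[Lemma~3.4]{HW},
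\begin{equation}\label{nobore}
\ell\ge1,\quad\hat Q(\ell)=1,\quad\hat S(\ell)=\hat S(1)\qquad\Longrightarrow\qquad\ell=1.
\end{equation}

\subsection{Horizontal sections}
For $1<b<H$ let $D_b=\Omega\cap\{Y>b\}$ and $A(b)=\frac12|D_b|$. Integrating the vertical momentum equation and the equation $\Delta u=-\gamma$ over $D_b$ gives
\begin{align}
\alpha A(b)&=\int_0^{f(b)}(P+V^2)(X,b)\,dX,\label{weight}\\
\int_{\Su^+\cap\{Y>b\}}q\,ds&=\gamma A(b)+\int_0^{f(b)}U(X,b)\,dX.\label{flux}
\end{align}
The next lemma localizes virial identities of the kind introduced by Starr \cite{St}.

\begin{lemma}\label{lem:virial}
If $\gamma>0$ and $1<b<H$, then
\begin{align}
q_c^2A(b)&\le4\int_b^Hu(0,Y)\,dY+12f(b)u(0,b),\label{area}\\
\int_{D_b}p&\le\alpha H|D_b|+9f(b)u(0,b).\label{intp}
\end{align}
\end{lemma}
\begin{proof}
Apply the divergence theorem in $D_b$ to $XTe_1$, $(Y-b)Te_2$ and $u\nabla u$. This gives
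\[
\int_{D_b}(P+U^2)=I_1,\qquad\int_{D_b}(P+V^2)=I_2,\qquad\int_{D_b}(|\nabla u|^2-\gamma u)=I_3.
\]
Here $I_2=\alpha\int_{D_b}(Y-b)\ge0$, while $I_1=-\int XUV\,dX$ and $I_3=\int uU\,dX$ are integrals over the section $Y=b$. Since $q^2=2P+|\nabla u|^2+2\gamma u$, it follows that
\[
\int_{D_b}q^2=4\int_{D_b}V^2+3I_1-I_2-2I_3,\qquad\int_{D_b}p=I_1+I_2-I_3.
\]
On each horizontal section $\int V^2\,dX\le\int|V|\,dX=2u(0,Y)$. Together with $|U|\le\sqrt5$, this also gives $|I_1|,|I_3|\le2\sqrt5f(b)u(0,b)$. Both inequalities follow.
\end{proof}

\subsection{A potential for the vertical force}
By the vertical momentum equation and the symmetry, there is a function $\chi$ on $\overline{\Omega^+}$ that vanishes on the axis and satisfies
\[
\chi_X=P+V^2+\alpha(Y-H)=\tfrac12(q_c^2+V^2-U^2)-\gamma u,\qquad\chi_Y=-UV.
\]
Differentiating, we find $\Delta\chi=-2\gamma V$. Thus \emph{$\chi$ is subharmonic in $\Omega^+$ when $\gamma>0$}. By \eqref{weight} and the formula for $\chi_X$,
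\begin{equation}\label{chi}
\begin{gathered}
\chi(f(b),b)\le\alpha A(b),\qquad \chi(X,0)\le(\tfrac12q_c^2-\gamma m)X,\\
\tfrac12U^2+\gamma u=\tfrac12q_c^2-\chi_X\quad\text{on the axis}.
\end{gathered}
\end{equation}
As $X\to\infty$ we have $\chi_X(X,0)\to\alpha(1-H)<0$. Since $\chi_Y$ is bounded, $\chi\to-\infty$ uniformly.

\section{Overturning and bounds on the Froude number}\label{sec:froude}
We begin with a comparison with laminar flows, in the manner of \cite{KN,LWW}.

\begin{lemma}\label{lem:laminar}
\begin{enumerate}[label=\rm(\alph*)]
\item If $\gamma\ge0$ and $\alpha+\gamma\le\frac18$, then $H>1/(4(\alpha+\gamma))$.
\item If $\gamma<0$, then $F^2<2\big(\sqrt{1+2/|\gamma|}-1\big)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose $m/H+\gamma H/2\ge0$. Then $u_H\ge0$ on $[0,H]$, so $u\le u_H$ in $\Omega$. The Hopf lemma at the crest gives $q_c<m/H+\gamma H/2$, that is, $\hat Q(H)>1$.

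In case (a), $\ell=1/(4(\alpha+\gamma))\ge2$ satisfies $\hat Q(\ell)\le(\frac12+\frac18)^2+\frac12<1$. By convexity $\hat Q\le1$ on $[1,\ell]$, so $H>\ell$.

In case (b), let $\ell_0=\sqrt{2m/|\gamma|}=\sqrt{1+2/|\gamma|}$. If $H\ge\ell_0$, then $m(1-Y/H)^2$ is a supersolution. It lies above $u$ and forces $q_c=0$, which is impossible. So $1<H<\ell_0$, and $\hat Q(H)>1$. By convexity, $2\alpha(\ell_0-1)=\hat Q(\ell_0)>1$.
\end{proof}

\begin{proposition}\label{prop:over}
For every $\ep\in(0,\pi/2)$ there is $\delta(\ep)\in(0,\frac18]$ such that every wave with $\gamma\ge0$ and $\alpha+\gamma\le\delta(\ep)$ satisfies $\min_\Su\theta<-\pi+\ep$.
\end{proposition}
\begin{proof}
Otherwise there are waves with $\gamma_n\ge0$, $\alpha_n+\gamma_n\to0$ and $f_n'=\cot\theta_n\le k:=\cot\ep$. Put $R_n=(\alpha_n+\gamma_n)^{-1/2}$. By Lemma~\ref{lem:laminar}(a), $1<R_n<H_n$ for large $n$. Extend $u_n$ by zero to $Y\ge0$ and set
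\[
v_n(X,Y)=R_n^{-1}u_n\big(f_n(R_n)+R_nX,\ R_nY\big).
\]
These functions are $\sqrt5$-Lipschitz, equal $m_n/R_n\to0$ on $Y=0$, and satisfy $\Delta v_n\ge-\gamma_nR_n\to0$. A subsequence converges locally uniformly to a function $v$ with $0\le v\le\sqrt5\,Y$. Extended by zero to $Y<0$, it is subharmonic in the plane.

The bound on $f_n'$ shows that $v=0$ where $Y>1$ and $X>k(Y-1)$. Hence the subharmonic function $(v-\sqrt5)^+$ vanishes outside the sector $\{Y\ge1,\ X\le k(Y-1)\}$, whose opening is $\pi-\ep$. It grows at most linearly, so it is zero by the Phragm\'en--Lindel\"of theorem. Then $v$ is bounded and subharmonic in the plane, and so $v\equiv0$.

On the other hand, the rescaled surfaces pass through $(0,1)$, and $q\to1$ near that point because $\alpha_nR_n\to0$. By \eqref{measure}, the measure $\Delta v$ has positive mass near $(0,1)$. This is a contradiction.
\end{proof}

The next lemma adapts Spielvogel's argument for irrotational waves \cite{Sp}.

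\begin{lemma}\label{lem:angle}
If $0\le\gamma\le\alpha/2$, then $\cos\theta\ge-\frac14$ on $\Su$.
\end{lemma}
\begin{proof}
On $\Be$ we have $p_Y=-2\alpha-\gamma U<0$ by Lemma~\ref{lem:basic}. At infinity $p$ tends to $2\alpha(1-Y)+\gamma u_1(Y)\ge0$. So the superharmonic function $p$ has no negative minimum, and $p\ge0$. By \eqref{frame}, on $\Su$,
\[
0\ge\partial_\nu p=-2\alpha\cos\theta-\gamma q-2q^2\partial_t\theta .
\]
The angle $\theta$ vanishes at the crest and at infinity, so it attains its minimum on $\Su^+$. There $\partial_t\theta=0$, and hence $\cos\theta\ge-\gamma/(2\alpha)\ge-\frac14$.
\end{proof}

Put $\alpha_*=\frac12\delta(\pi/3)$. Proposition~\ref{prop:over} and Lemma~\ref{lem:angle} together show that
\begin{equation}\label{gap}
\text{there is no wave with }\alpha=\alpha_*\text{ and }0\le\gamma\le\tfrac12\alpha_*.
\end{equation}

\section{Strong adverse vorticity}\label{sec:strong}
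For a wave with $\gamma>0$, consider the condition
\begin{equation}\label{NK}
\gamma H\le K,\qquad\text{and}\qquad U\ge0\text{ at every point of the axis where }u<\tfrac18.
\end{equation}
Its second part excludes thin necks. We show that the condition improves itself when $\alpha/\gamma^2$ is small.

\begin{proposition}\label{prop:barrier}
There are absolute constants $K>2$ and $\ep_0>0$ with the following property. If a wave with $\gamma>0$ and $\alpha\le\ep_0\gamma^2$ satisfies \eqref{NK}, then $q_c^2\ge\frac34$,
\begin{equation}\label{better}
\gamma H\le\tfrac12K,\qquad\text{and}\qquad U>0\text{ at every point of the axis where }u<\tfrac14.
\end{equation}
\end{proposition}
\begin{proof}
In this proof $c$ and $C$ are absolute, and in particular independent of $K$. We will take $K$ large and then $\ep_0\le K^{-2}$ small. Recall that $\gamma<1$. First, $q_c^2\ge1-2\alpha H\ge1-2\ep_0K\ge\frac34$.

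\emph{Step 1: the force on each section is small.} Let $1<b<H$. If $u(0,b)<\frac18$, then by \eqref{NK} the function $u(0,\cdot)$ is nonincreasing on $[b,H]$, so it is at most $u(0,b)\le f(b)$ there. If $u(0,b)\ge\frac18$, then $f(b)\ge\frac18$, so $u\le6/\gamma\le48f(b)/\gamma$. In either case \eqref{area} gives $A(b)\le CKf(b)/\gamma^2$. Hence $\alpha A(b)\le CK\ep_0f(b)$, and for small $\ep_0$ we get from \eqref{chi} that
\begin{equation}\label{chiS}
\chi\le\tfrac1{16}X\qquad\text{on }\Su^+.
\end{equation}

\emph{Step 2: there are no thin necks.} Let $\mu=\max\{\frac1{16},\frac12q_c^2-\gamma m\}$. By \eqref{chi}, \eqref{chiS} and the maximum principle, $\chi\le\mu X$ in $\Omega^+$. Hence $\chi_X\le\mu$ on the axis, where therefore
\[
\tfrac12U^2+\gamma u\ge\min\{\tfrac5{16},\gamma m\}\ge\tfrac14\gamma.
\]
So $u(0,\cdot)$ has no critical point at which its value is below $\frac14$. Since $u(0,0)=m>\frac12$ and $u(0,H)=0$, the set where $u(0,\cdot)<\frac14$ is a single interval ending at $H$, and $U>0$ on it.

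\emph{Step 3: a tall wave contains a long column.} Suppose that $h:=\gamma H>K/2$. For the rest of the proof we multiply all lengths, as well as $u$ and $\chi$, by $\gamma$. The velocity and $p$ are unchanged, the vorticity becomes $1$, gravity becomes $\alpha/\gamma\le\ep_0$, and the crest height becomes $h\le K$. Now $u\le6$, and \eqref{chiS} still holds.

By Lemma~\ref{lem:basic} there is $a\in[2,7]$ with $f(a)\le2$. On the section $Y=a$ we have $p\ge-C$, and $\chi\le CX$ for $X\ge0$. Let $r^2=X^2+(Y-a+1)^2$. The functions $(Y-a+1)/r^2$ and $X/r^2$ are harmonic in the bounded domain $D_a$. By the maximum principle,
\[
p\ge-C\,\frac{Y-a+1}{r^2}\ \text{ in }D_a,\qquad\chi\le\frac X{16}+C\,\frac X{r^2}\ \text{ in }D_a\cap\{X>0\}.
\]
For $K$ large and $Y\ge h/4$, it follows that $p\ge-C/h$, and that on the axis
\[
\tfrac12U^2+u\ge\tfrac5{16}-C/h^2\ge\tfrac14.
\]
Thus $|u_Y|\ge\frac12$ on each component of $\{Y\in[h/4,h]:u(0,Y)<\frac18\}$. Such a component has length at most $\frac14$ and must contain an endpoint of $[h/4,h]$. Therefore $f(Y)\ge u(0,Y)\ge\frac18$ on $[h/4+1,h-1]$.

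Choose $b\in[h/4+1,h/4+6]$ with $f(b)\le2$. Then $D_b$ contains the rectangle $E=(-\frac18,\frac18)\times(b,h-1)$.

\emph{Step 4: the column cannot be long.} By \eqref{area}, $|D_b|\le Ch$. By \eqref{intp}, $\int_{D_b}p\le C\ep_0K^2+C\le C$. Since $p\ge-C/h$ in $D_b$, we conclude that $\int_{D_b}|p|\le C$.

Take a cutoff $\varphi=\varphi_1(X)\varphi_2(Y)\in C_{\mathrm c}^\infty(E)$ with $0\le\varphi\le1$, $|\Delta\varphi|\le C$, $\int|\varphi_Y|\le C$ and $\int\varphi\ge ch$. Put $e=u_{YY}+\frac12$. By \eqref{p},
\[
4\int e^2\varphi\le-\int p\,\Delta\varphi\le C.
\]
Integrating by parts and using the Cauchy--Schwarz inequality, we get
\[
\frac12\int\varphi=\int e\varphi+\int u_Y\varphi_Y\le C\Big(\int\varphi\Big)^{1/2}+C.
\]
Hence $h\le C$, which contradicts $h>K/2$ when $K$ is large.
\end{proof}

\section{Uniform regularity}\label{sec:reg}
In this section and the next we fix $\alpha_0>0$ and consider waves with
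\begin{equation}\label{compact}
\alpha\ge\alpha_0,\qquad|\gamma|\le1/\alpha_0.
\end{equation}
Then $\alpha$ and $H$ are bounded. Constants may depend on $\alpha_0$, and on $\delta$ where it appears, but not on $q_c$. We often use the identity $q^2=q_c^2+2\alpha(H-Y)$.

\subsection{Geometry of the fluid domain}
\begin{lemma}\label{lem:geom}
We have $|\nabla u|\le Cq$ in $\Omega$. For $1<a<b<H$,
\begin{gather}
\int_{\Su^+\cap\{Y>b\}}q\,ds\le Cq(b)f(b),\label{length}\\
f(b)\ge c(H-b),\qquad f(a)\ge f(b)-C(H-a).\label{cone}
\end{gather}
\end{lemma}
\begin{proof}
The function $|\nabla u|^2-q^2$ is subharmonic, vanishes on $\Su$ and is bounded on $\Be$. It is therefore at most $C(H-Y)\le Cq^2$.

If $\gamma\le0$, then \eqref{length} follows from \eqref{flux}. If $\gamma>0$, we use in addition that $P\le q^2/2$, so that $A(b)\le Cq(b)^2f(b)$ by \eqref{weight}. Since $q$ is concave, the left side of \eqref{length} is at least $\int_b^Hq\,dY\ge\frac12q(b)(H-b)$. This gives the first inequality in \eqref{cone}.

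For the second, assume first that $H-a\le2(H-b)$ and $f(a)<f(b)$. Let $(a',b')$ be the component of $\{f>f(a)\}$ containing $b$, so that $a\le a'$. Consider the overhanging region $D=\{f(a)<X<f(Y),\ a'<Y<b'\}$. The divergence theorem in $D$ gives
\[
\alpha|D|=\int_{a'}^{b'}UV\,dY,\qquad\int_{\Su\cap\partial D}q\,ds=\gamma|D|-\int_{a'}^{b'}V\,dY,
\]
where the integrals in $Y$ are taken along $X=f(a)$. Hence $\int_{\Su\cap\partial D}q\,ds\le Cq(a)(H-a)$. The arc of $\Su^+$ between the heights $a'$ and $b$ has length at least $f(b)-f(a)$, and on it $q\ge q(b)\ge q(a)/\sqrt2$. So $f(b)-f(a)\le C(H-a)$. The general case follows by summing over the levels $H-2^{-j}(H-a)$.
\end{proof}

\subsection{Bounds on second derivatives}
\begin{lemma}\label{lem:chart}
Let $z_0\in\Su$ with $q(z_0)\ge\delta$, let $M>2$, and suppose that $|D^2u|\le4M$ in $\Omega\cap B_{2/M}(z_0)$. Multiply lengths and $u$ by $M$. Then, in a square of side $c$ centered at $z_0$ and aligned with the tangent, the arc of $\Su$ through $z_0$ is a graph with $C^{2+1/2}$ norm at most $C$. The part of the square on the inner side of this arc lies in $\Omega$, and the $C^{2+1/2}$ norm of $u$ there is at most $C$.
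\end{lemma}
\begin{proof}
After rescaling, $|D^2u|\le4$. Near $z_0$ the arc therefore has curvature at most $8/\delta$, and is a $C^{1,1}$ graph in a square of definite size. Along segments that start on the arc and point in the direction $-\nu(z_0)$, the function $u$ grows at a rate of at least $\delta/4$, provided the square is small. So these segments do not meet $\Su$ again.

In the region they sweep out, $|\Delta\log|\nabla u||\le C|D^2u|^2/|\nabla u|^2\le C$, because $U$ and $V$ are harmonic. On the arc, $\log|\nabla u|=\log q$. The $C^{1+1/2}$ estimate for the Dirichlet problem \cite[Section~8.11]{GT} bounds $\log|\nabla u|$ in a smaller square. Then \eqref{frame} bounds $\theta$ in $C^{1+1/2}$, and the lemma follows.
\end{proof}

The next proof uses a logarithmic cutoff, as in the two-dimensional Liouville argument of \cite{BCN}.

\begin{proposition}\label{prop:C2}
For every $\delta>0$ we have $|D^2u|\le C$ in $\Omega\cap\{q\ge\delta\}$.
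\end{proposition}
\begin{proof}
We first claim that
\begin{equation}\label{small}
\int_{\Omega\cap B_r(z_0)}|D^2u|^2\longrightarrow0\qquad\text{as }r\to0,
\end{equation}
uniformly over all waves satisfying \eqref{compact} and all $z_0\in\Su$ with $q(z_0)\ge\delta/2$. By symmetry we may assume that $z_0=(X_0,Y_0)$ has $X_0\ge0$, and integrate over $\Omega^+$ only.

Let $\rho$ be small. If $B_\rho(z_0)$ meets the axis, then $H-Y_0\le C\rho$ by \eqref{cone}, and so $q_c\ge\delta/4$. By Lemma~\ref{lem:basic}, $U\ge q_c-C\rho>0$ on the part of the axis in $B_\rho(z_0)$. Thus in every case $\theta$ is smooth on $\overline{\Omega^+}\cap B_\rho(z_0)$, is bounded by $\pi$, and vanishes on the axis there.

Testing \eqref{measure} with a cutoff shows that $\Su\cap B_\rho(z_0)$ has length at most $C\rho$. Testing \eqref{theta} with $\theta\varphi^2$, where $0\le\varphi\le1$ is supported in $B_\rho(z_0)$, then gives
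\[
\int_{\Omega^+}|\nabla u|^2|\nabla\theta|^2\varphi^2\le C\int|\nabla\varphi|^2+C\rho.
\]
By \eqref{frame}, $|D^2u|^2\le3|\nabla u|^2|\nabla\theta|^2+2\gamma^2$. A logarithmic cutoff therefore bounds the integral in \eqref{small} by $C/\log(\rho/r)+C\rho$. This proves the claim.

Now let $\kappa=(q^2-\delta^2/4)^+$ and $\Theta=\sup_\Omega\kappa|D^2u|$, which is finite for each wave. Suppose that $\Theta$ is large. Choose $z_1$ with $\kappa(z_1)M\ge\Theta/2$, where $M=|D^2u(z_1)|$, so that $M$ is large too. In the disk about $z_1$ of radius $\kappa(z_1)/(4\alpha)\ge c\Theta/M$ we have $\kappa\ge\kappa(z_1)/2$. Hence $|D^2u|\le4M$ and $q\ge\delta/2$ there.

The bounded harmonic functions $U-\gamma Y$ and $V$ extend across the bed by reflection. Interior estimates therefore give $\operatorname{dist}(z_1,\Su)\le C/M$. Let $z_0\in\Su$ be a nearest point to $z_1$, and apply Lemma~\ref{lem:chart} at $z_0$. If $z_1$ lies in the middle half of the resulting square, the H\"older bound gives $|D^2u|\ge M/2$ on a set of area $c/M^2$ near $z_1$. If it does not, then $\operatorname{dist}(z_1,\Su)\ge c/M$, and we use the mean value property of $D^2u$. In both cases
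\[
\int_{\Omega\cap B_{C/M}(z_0)}|D^2u|^2\ge c.
\]
This contradicts \eqref{small} when $M$ is large. Hence $\Theta\le C$.
\end{proof}

\subsection{Nondegeneracy of the conformal map}
\begin{proposition}\label{prop:conf}
If $q_c\ge\delta$, then $c\le|\nabla\eta|\le C$ in $\mathcal R$.
\end{proposition}
\begin{proof}
The function $\log|\nabla\eta|$ is bounded and harmonic, and extends evenly across $y=0$. So it suffices to prove the bounds on $\Gamma$. Let $\tau=1-y$, viewed as a function on $\Omega$. It is harmonic, equals $1$ on $\Be$ and $0$ on $\Su$, and satisfies $|\nabla\tau|=1/|\nabla\eta|$.

By Proposition~\ref{prop:C2} and Lemma~\ref{lem:chart}, the surface has boundary charts of uniform size. The boundary gradient estimate gives $|\nabla\tau|\le C$ on $\Su$. Moreover, each point of $\Su$ is touched by an interior disk $B_\rho(z_1)$ of a uniform radius $\rho<\frac14$. By Hopf's barrier, it remains to show that $\tau(z_1)\ge c$.

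Write $z_1=(X_1,Y_1)$ with $X_1\ge0$. Since $H-Y_1\ge\rho$, it follows from \eqref{cone} that there are $C_1$ and $c_1<1$ with
\[
f(Y)\ge X_2:=\max\{X_1-C_1,\ c_1\rho\}\qquad\text{for }0<Y\le Y_1.
\]
Move from $z_1$ horizontally to $(X_2-c_1\rho,Y_1)$, and then vertically down to the height $\frac12$. By \eqref{shape}, a disk in $\Omega$ stays in $\Omega$ when it is moved toward the axis. So this path has bounded length and keeps a distance $c_1\rho$ from $\partial\Omega$. The maximum principle gives $\tau\ge1-Y$, so $\tau\ge\frac12$ at the end of the path. Harnack's inequality now yields $\tau(z_1)\ge c$.
\end{proof}

\section{Waves of greatest height}\label{sec:extreme}
By a \emph{wave of greatest height} we mean a solution of \eqref{problem} with $H=1+1/(2\alpha)$ that has the following properties. The domain has the form \eqref{shape}, the function $u$ is Lipschitz, even in $X$ and nonincreasing in $|X|$, and both $u$ and $\Su$ are $C^2$ away from the crest. The crest is a corner of $120^\circ$ if $f(Y)/(H-Y)\to\sqrt3$ as $Y\nearrow H$.

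The key point is that monotonicity prevents a flat crest, whatever the sign of $\gamma$.

\begin{lemma}\label{lem:notflat}
There is $\rho_0>0$ such that, for $q_c^2\le\rho\le\rho_0$, the length of $\Su^+\cap\{Y>H-\rho\}$ is at most $C\rho$.
\end{lemma}
\begin{proof}
Note that $H-1=(1-q_c^2)/(2\alpha)\ge c$. We first show that $f(H-\rho)\le C\rho$. Let $\Lambda>1$ be a large constant, and put $R=\Lambda\rho$ and $Y_1=H-\rho-R$. We take $\rho_0$ so small that $\Lambda\rho_0$ is small. Suppose $f(H-\rho)\ge C_2R$, where $C_2$ is large enough that \eqref{cone} places the disk $D=B_R((0,Y_1))$ inside $\Omega$.

Let $N$ be the maximum of $u(0,Y)$ over $|Y-Y_1|\le R/2$. It bounds $u$ in this whole horizontal band. Slide a disk of radius $R/4$, centered at height $Y_1$, from $X=+\infty$ to the left until it touches $\Su$ at some point $z_*$. With $r$ the distance to its center, the function
\[
(N+|\gamma|R^2)\log_2(4r/R)-\tfrac14|\gamma|\big(r^2-\tfrac1{16}R^2\big)
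\]
is a nonnegative supersolution for $R/4<r<R/2$. It vanishes at $r=R/4$ and is at least $N$ at $r=R/2$, so it lies above $u$. Hence $q(z_*)\le C(N/R+R)$. But $z_*$ is at least $3R/4$ below the crest, so $q(z_*)\ge cR^{1/2}$. As $R$ is small, $N\ge cR^{3/2}$.

In $D$, the function $u-\gamma(R^2-|z-(0,Y_1)|^2)/4$ is harmonic with nonnegative boundary values. Harnack's inequality and the smallness of $R$ give $u\ge cR^{1/2}\operatorname{dist}(z,\partial D)$ in $D$. In particular $u(0,H-2\rho)\ge cR^{1/2}\rho$. On the other hand, $|\nabla u|\le Cq$ and $q_c^2\le\rho$ give $u(0,H-2\rho)\le C\rho^{3/2}$. Thus $\Lambda\le C$, which is false if $\Lambda$ was chosen large. So $f(H-\rho)\le C_2\Lambda\rho$.

By \eqref{length}, the part of $\Su^+$ between the heights $H-\rho$ and $H-\rho/2$ has length at most $Cf(H-\rho)\le C\rho$. If $\rho\le2q_c^2$, the same bound holds for the whole part above $H-\rho$, since $q$ is comparable to $q_c$ there. Summing dyadically completes the proof.
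\end{proof}

\begin{proposition}\label{prop:extreme}
Every sequence of waves satisfying \eqref{compact} with $q_c\to0$ has a subsequence that converges to a wave of greatest height with a $120^\circ$ corner. The convergence is locally uniform, both for the functions $u_n$ extended by zero and for the surfaces parameterized by arclength from the crest.
\end{proposition}
\begin{proof}
\emph{Step 1: the limit.} After extraction, the parameters converge, $H_n\to H=1+1/(2\alpha)$, and $u_n\to u$ locally uniformly. The arclength parameterizations of $\Su_n^+$ converge to a curve $(X(\sigma),Y(\sigma))$, $\sigma\ge0$, with $Y$ nonincreasing. By Lemma~\ref{lem:notflat} and \eqref{cone}, for small $\sigma>0$,
\begin{equation}\label{corner}
c\sigma\le H-Y(\sigma)\le\sigma,\qquad c\sigma\le X(\sigma)\le\sigma .
\end{equation}
So $q>0$ and $X>0$ on the curve for all $\sigma>0$. By Proposition~\ref{prop:C2} and Lemma~\ref{lem:chart}, the convergence holds in $C^2$ in boundary charts around these points. The boundary conditions and the second equation in \eqref{theta} thus pass to the limit.

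Suppose that $Y'(\sigma_0)=0$ for some $\sigma_0>0$. At that point $V=0$, and \eqref{theta} gives $\partial_\nu V=0$. Since $V\le0$, the Hopf lemma forces $V\equiv0$ in the chart. The set $\{\sigma>0:Y'=0\}$ is therefore open and closed, and by \eqref{corner} it is empty.

Let $\ell=\lim_{\sigma\to\infty}Y(\sigma)\ge1$. We have shown that the curve is a graph $X=f(Y)$ over $(\ell,H)$, and $f_n\to f$ there. By \eqref{length}, $X(\sigma)\to\infty$. Then \eqref{cone} shows that $f_n\to\infty$ uniformly on $(0,\ell]$. So the limiting domain has the form \eqref{shape} with $f=\infty$ on $(0,\ell]$, and $\Delta u=-\gamma$ in it.

\emph{Step 2: behavior at infinity.} For $\sigma\ge1$ the curvature is bounded, and $Y'=\sin\theta$ is integrable. So $\sin\theta\to0$, and since $X(\sigma)\to\infty$ we get $\theta\to0$. By monotonicity in $X$ and the uniform $C^2$ bounds, $u$ converges in $C^1$ to $u_\ell$ as $X\to\infty$. The dynamic boundary condition gives $\hat Q(\ell)=1$. The flow force of the limit is $\hat S(1)$, so $\hat S(\ell)=\hat S(1)$. By \eqref{nobore}, $\ell=1$, and the limit is a solitary wave.

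\emph{Step 3: the corner.} We use the Weiss monotonicity formula in the form of \cite{VW}. Move the origin to the crest, so that $q^2=-2\alpha Y$. Then $|\nabla u|^2\le C|Y|$ and $u\le C|Y|^{3/2}$. Below, all integrals are restricted to $\Omega$. Apply the divergence theorem to $Tz$ and to $u\nabla u$. Both fields are bounded, so the crest contributes nothing, and for almost every small $r$
\begin{align*}
\int_{B_r}(3q^2-4\gamma u)&=r\int_{\partial B_r}(q^2+|\nabla u|^2-2u_r^2-2\gamma u),\\
\int_{B_r}(|\nabla u|^2-\gamma u)&=\int_{\partial B_r}uu_r .
\end{align*}
Hence the bounded function $W(r)=r^{-3}\int_{B_r}(|\nabla u|^2+q^2)-\frac32r^{-4}\int_{\partial B_r}u^2$ satisfies
\[
W'(r)=2r^{-5}\int_{\partial B_r}\big(z\cdot\nabla u-\tfrac32u\big)^2+O(r^{-1/2}).
\]
It follows that $|z|^{-5}(z\cdot\nabla u-\frac32u)^2$ is integrable near the origin. So every locally uniform limit $u^0$ of the functions $r^{-3/2}u(rz)$, $r\to0$, is homogeneous of degree $\frac32$.

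Such a limit is nonnegative, even in $X$, nonincreasing in $|X|$, zero for $Y\ge0$, and harmonic where it is positive. Thus $\{u^0>0\}$ is either empty or the sector $|X|<-\sqrt3\,Y$. In both cases $\Delta u^0$ is supported on the rays $|X|=-\sqrt3\,Y$.

By \eqref{corner}, the rescaled surface points $(f(-r)/r,-1)$ stay bounded. By \eqref{measure}, any limit of these points belongs to the support of $\Delta u^0$ for a corresponding limit $u^0$. Hence $f(-r)/r\to\sqrt3$.
\end{proof}

\section{Existence results}\label{sec:exist}
\subsection{The global curve}
Let $\gamma(\alpha)$ be either a constant less than $1$ or the function $\varpi\sqrt\alpha$. In both cases $\alpha+\gamma(\alpha)=1$ has a unique positive root $\alpha_\crit$, and $\alpha+\gamma(\alpha)<1$ on $(0,\alpha_\crit)$.

\begin{proposition}\label{prop:curve}
There is a continuous curve $\mathscr C=\{(w(s),\alpha(s)):0<s<\infty\}\subset\mathcal X\times(0,\alpha_\crit)$ of monotone waves with $\gamma=\gamma(\alpha)$. It tends to $(0,\alpha_\crit)$ as $s\to0$, and
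\begin{equation}\label{blowup}
\|w(s)\|_{\mathcal X}+\frac1{\lambda(s)}+\frac1{\alpha(s)}\longrightarrow\infty\qquad\text{as }s\to\infty.
\end{equation}
\end{proposition}
\begin{proof}
For constant $\gamma$ this is \cite[Theorem~7.4 and Lemmas~7.5--7.7]{HW}, and \eqref{blowup} is the first display in the proof of \cite[Theorem~7.8]{HW}. For $\gamma=\varpi\sqrt\alpha$ we apply the same argument to $\mathscr F(w;\gamma(\alpha),\alpha)$, which is real analytic for $\alpha>0$. We check its ingredients in turn.

The derivative $\mathscr F_w$ at any point is the operator of \cite{HW} for the constant value $\gamma(\alpha)$. So the statements on local properness, invertibility at $w=0$ and the Fredholm index \cite[Lemmas~5.5, 5.6 and~7.3]{HW} apply unchanged. So do the nonexistence of bores, the supercriticality of waves of elevation and the closedness of the condition $V<0$ \cite[Lemma~3.4, Theorem~3.8 and Proposition~4.2]{HW}, each of which concerns a single solution. The compactness lemma and the openness of $V<0$ \cite[Lemma~3.5 and Proposition~4.3]{HW} compare different solutions. Their proofs use only that the coefficients of the equations converge, which remains true when $\gamma_n\to\gamma$ along with $\alpha_n\to\alpha$.

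It remains to check the small-amplitude theory. Put $\ep=1-\gamma-\alpha$. At $\alpha_\crit$ we have $d\ep/d\alpha=-(1+\alpha_\crit)/(2\alpha_\crit)\neq0$, so $\ep$ is an analytic local parameter. In terms of $w_1$ and $\tilde w_2=w_2+\gamma w_1$, the linear part of $\mathscr F$ is
\[
\big(\tilde w_2,\ 2(\tilde w_{2y}-w_{1y}+(1-\ep)w_1)\big),
\]
which does not involve $\gamma$. Letting $\gamma$ depend on $\ep$ thus changes $\mathscr F$ only by terms of order $\ep|w|^2$. The center manifold theorem of \cite{CWW19} allows the coefficients to depend smoothly on the parameter. It therefore yields, as in \cite[Theorem~7.2]{HW}, a reversible equation for $a=w_1(\cdot,1)$ with leading terms
\[
a''=3\ep a-\tfrac32(\gamma_\crit^2-3\gamma_\crit+3)a^2+\cdots,\qquad\gamma_\crit=\gamma(\alpha_\crit).
\]
The existence, monotonicity, local uniqueness and nondegeneracy of the small waves in \cite[Theorem~7.1]{HW} are deduced from this equation alone.

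The hypotheses of the global bifurcation theorem \cite[Theorem~B.1]{HW} are now verified. The proofs of \cite[Lemmas~7.5--7.7]{HW} use only the facts listed above. They show that all solutions on the curve are monotone waves and that \eqref{blowup} holds.
\end{proof}

\subsection{Proof of the main results}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\mathscr C$ be the curve of Proposition~\ref{prop:curve}. Suppose that \eqref{new} fails. Then along some sequence $s_n\to\infty$ we have \eqref{compact} and $q_c\ge\delta$, for some $\alpha_0,\delta>0$. By Proposition~\ref{prop:conf},
\[
c\le|\nabla\eta|\le C\qquad\text{and}\qquad1-2\alpha(\eta-1)\ge\delta^2\qquad\text{in }\mathcal R.
\]
In particular $\lambda\ge c$. By \cite[Proposition~6.1]{HW}, these inequalities and bounds on the parameters control the $C^{3+\beta}$ norms of $\eta$ and $\zeta$. This contradicts \eqref{blowup}, and so \eqref{new} holds.

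If $F$ does not tend to infinity, there are sequences $s_n\to\infty$ along which it is bounded. Along each of them $q_c\to0$ by \eqref{new}, and Proposition~\ref{prop:extreme} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:which}]
(a) For fixed $\gamma<0$, Lemma~\ref{lem:laminar}(b) bounds $F$. For fixed $\varpi<0$ it gives $F^2<2\sqrt{1+2F/|\varpi|}$, which also bounds $F$.

Put $\gamma_0=\frac12\alpha_*$ and $\varpi_0=\frac12\sqrt{\alpha_*}$. If $0\le\gamma\le\gamma_0$ or $0\le\varpi\le\varpi_0$, then $0\le\gamma(\alpha_*)\le\frac12\alpha_*$ and $\alpha_\crit>\alpha_*$. By \eqref{gap} the curve cannot cross $\alpha=\alpha_*$, so $F^2<1/\alpha_*$ along it.

(b) Take $K$ and $\ep_0$ from Proposition~\ref{prop:barrier}. Put $\varpi_1=\ep_0^{-1/2}$, and choose $\gamma_1\in(\frac12,1)$ with $1-\gamma_1\le\ep_0\gamma_1^2$. In both cases $\alpha\le\ep_0\gamma^2$ along the whole curve.

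Let $J$ be the set of $s$ for which \eqref{NK} holds. It contains all small $s$, because the flow is then close to a shear flow with $H=1$ and $U\ge1-\gamma(\alpha_\crit)>0$. The axis corresponds to the fixed segment $x=0$ in $\overline{\mathcal R}$, on which $u$ and $U$ depend continuously on $s$. So $J$ is closed. It is also open, since every wave in $J$ satisfies \eqref{better}, and \eqref{better} implies \eqref{NK} for all nearby waves. Thus $J=(0,\infty)$.

Consequently $H\le K/\gamma$ and $q_c^2\ge\frac34$ along $\mathscr C$. By \eqref{new}, $F\to\infty$. Finally $1-q_c^2\le2K\alpha/\gamma\to0$, since $\gamma$ is either constant or equal to $\varpi\sqrt\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:over}]
By Theorem~\ref{thm:which}(a) we have $\varpi>0$. As $F\to\infty$, both $\gamma=\varpi/F$ and $\alpha/\gamma=1/(\varpi F)$ tend to zero. Lemma~\ref{lem:laminar}(a) gives $H\ge1/(5\gamma)=F/(5\varpi)$ for large $s$, and Proposition~\ref{prop:over} gives $\min_\Su\theta\to-\pi$. The upper bound on $H$ is part of Theorem~\ref{thm:which}(b).
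\end{proof}

\end{document}
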